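\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Ponderomotive Quasi-Static Limit of the\\
Relativistic Vlasov Maxwell System over a Diffraction Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Laser wakefield acceleration is commonly described by the ponderomotive
quasi-static model. The fast motion of the electrons is averaged out, and the laser
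envelope solves a Schr\"odinger equation coupled to the plasma. To our knowledge, all
derivations of this model from the Relativistic Vlasov Maxwell system are formal. We
justify it in three dimensions, for a warm plasma, at relativistic intensity, and over
the distance on which the pulse diffracts. If $\eps$ is the laser wavelength, the fields
have size $\eps^{-1}$ and must be followed for a time of order $\eps^{-1}$. We prove that
the kinetic solution exists for that long in a window moving with the pulse, and that it
is described by the model up to $O(\eps)$, as long as the model has a regular solution.
No smallness, analyticity or Penrose condition is needed. The proof adapts the time
averaging introduced by Cheverry, Ibrahim and Preissl for magnetized plasmas. We apply it
to the characteristics and also to the wave operator, and we recover the derivative lost
in the coupling by averaging in momentum.
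\end{abstract}

\noindent\textbf{\textit{Keywords---}} Vlasov Maxwell, Laser Plasma Interaction,
Diffractive Geometric Optics, Averaging

\tableofcontents

\section{Introduction and Main Results}

We consider an electron gas on a fixed neutralizing background, governed by the
Relativistic Vlasov Maxwell (RVM) system
\begin{align}
&\partial_tf+v\cdot\nabla_Xf+(E+v\times B)\cdot\nabla_\xi f=0,\label{V}\\
&\partial_tE-\nabla_X\times B=-\int vf\,d\xi-\partial_t\cP,\qquad
 \nabla_X\cdot E=\int f\,d\xi-n_0-\nabla_X\cdot\cP,\label{M1}\\
&\partial_tB+\nabla_X\times E=0,\qquad \nabla_X\cdot B=0.\label{M2}
\end{align}
The position is $X=(x,z)\in\T^2\times\R$, where $\T^2$ is any flat torus. The momentum is
$\xi=(p,\xi_z)\in\R^2\times\R$, with $\gamma=\sqrt{1+|\xi|^2}$ and $v=\xi/\gamma$. The
signs of $E$ and $B$ are reversed so that the charge is $+1$. Without a subscript,
$\nabla$ and $\Delta$ act on $x$ only. In the past the plasma is at equilibrium:
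\begin{equation}\label{past}
(f,E,B)=(\mu,0,0)\ \text{ for }t\le0,\qquad 0\le\mu\in C_c^\infty(\R^3),\quad
\int\mu\,d\xi=n_0>0,\quad\int v\mu\,d\xi=0.
\end{equation}
Given $0<\eps\le1$, put
\[
s=t-z,\qquad r=\tfrac12(t+z),\qquad\zeta=\eps r,\qquad\theta=s/\eps,\qquad h=\gamma-\xi_z>0 .
\]
The pulse is launched by an antenna, which is a prescribed transverse polarization
\[
\cP=\eps\,\Im\big(q(s,\zeta,x)e^{i\theta}\big),\qquad q\in C^\infty(\R^2\times\T^2;\mathbb C^2),
\qquad q=0\ \text{ if }s\le0\text{ or }\zeta\le0 .
\]
The antenna is resonant with light. It builds a pulse of amplitude $\eps^{-1}$, in which
the electrons oscillate with momenta of size one. It may be switched off afterwards.

In this scaling $\eps$ is the ratio of the plasma frequency to the laser frequency. The
length and width of the pulse are comparable to the plasma wavelength, and its diffraction
length is of order $\eps^{-1}$. This is the regime of laser wakefield accelerators
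\cite{TD,ESL}. One diffraction length contains about $\eps^{-2}$ laser wavelengths, so that
theory and simulation rely heavily on a reduced model, due to Sprangle, Esarey and Ting
\cite{SET} and, in kinetic form, to Mora and Antonsen \cite{MA}.

At leading order the model reads as follows. The unknowns are a density
$\bar F(s,\zeta,x,P,h)$ with $P\in\R^2$, an envelope $a(s,\zeta,x)\in\mathbb C^2$, and slow
potentials $(\bar A,\bar\Phi,\bar\psi)(s,\zeta,x)\in\R^2\times\R\times\R$. Set
$\bar\mm=1+|P-\bar A|^2+\frac12|a|^2$. For each $\zeta$, the density $\bar F$ is constant along
\begin{equation}\label{Q1}
\frac{dx}{ds}=\frac{P-\bar A}h,\qquad
\frac{dP}{ds}=-\nabla\bar\Phi-\frac{\nabla\bar\mm}{2h}-\frac{\bar\mm}{2h^2}\nabla\bar\psi,\qquad
\frac{dh}{ds}=-\partial_s\bar\psi-\frac{P-\bar A}h\cdot\nabla\bar\psi .
\end{equation}
The term $|a|^2$ in $\bar\mm$ produces the relativistic ponderomotive force. With all
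integrals taken in $dP\,dh$, the fields solve
\begin{gather}
2i\partial_\zeta a-\Delta a+\Big(\int\frac{\bar F}h\Big)a=q,\label{Q2}\\
-\Delta\bar\psi=\int\bar F-n_0,\qquad
-\Delta\bar A-\nabla\bar\Phi=\int\frac{P-\bar A}h\bar F,\qquad
(\partial_s-\Delta)\bar\Phi=\int\frac{\bar\mm}{2h^2}\bar F-\frac{n_0}2,\label{Q3}\\
\partial_s\bar\psi+\nabla\cdot\bar A+\bar\Phi=0.\label{Q4}
\end{gather}
Equations \eqref{Q3} are Maxwell's equations for fields depending only on $(t-z,x)$,
written in the gauge \eqref{Q4}. Any other gauge is brought to this one by solving a heat
equation. We regard $\mu$ as a function of $(p,h)$. A solution of
\eqref{Q1}--\eqref{Q4} is called \emph{regular on $[0,L]\times[0,T]$} if
\begin{itemize}
\item it is $C^\infty$ for $s\le L$, $\zeta\le T$;
\item $\bar F=\mu$ and the other unknowns vanish when $s\le0$ or $\zeta\le0$;
\item $\bar F$ vanishes for $(P,h)$ outside a compact subset of $\{h>0\}$.
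\end{itemize}
The last condition says that the wave traps no electron.

The problem we address is whether this model approximates RVM. The averaged force on a
single particle in a given wave is classical; see for instance \cite{BMS}. Mathematical
work on the self-consistent problem has followed two lines. The first studies equations
that have already been reduced, such as the one-dimensional kinetic model of
\cite{CL,BL} or the relativistic Schr\"odinger equation of \cite{BHS}. The second is
nonlinear geometric optics for hyperbolic systems \cite{JMR95,JMR98}. It includes Texier's
derivation of the Zakharov equations from a fluid plasma with non-relativistic
oscillations \cite{Tex}. We know of no derivation of \eqref{Q1}--\eqref{Q4} from RVM, in any
dimension. The Cauchy theory does not supply one. The continuation criterion of Glassey
and Strauss \cite{GS} and the recently announced global regularity theorem \cite{OAI}
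concern fixed data, and do not describe this singular limit.

The closest method is that of Cheverry, Ibrahim and Preissl \cite{CIP}, who treat a hot,
dilute plasma in a static magnetic field of size $\eps^{-1}$. They straighten the field so
that one fast periodic variable remains, and they cancel the factor $\eps^{-1}$ by a
non-stationary phase argument in time. This gives a lifetime of order one. We follow the
same plan for a large field which is itself an unknown, at density one, and for times of
order $\eps^{-1}$. We work in the moving window
\[
\Omega_\eps=\{(t,X):\ s\le L,\ r\le T/\eps\},
\]
which contains the causal past of each of its points.

\begin{theorem}[Lifetime of order $\eps^{-1}$ and convergence to the model]\label{T1}
Let $L,T>0$. Assume that \eqref{Q1}--\eqref{Q4} has a regular solution on
$[0,L]\times[0,T]$. Then there are $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$, the problem
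\eqref{V}--\eqref{past} has a smooth solution on $\Omega_\eps$ with $f=0$ for $|\xi|\ge C$.
It is unique among $C^1$ solutions with bounded momentum support. Put
$A^0=\bar A+\Re(ae^{i\theta})$. Everywhere on $\Omega_\eps$,
\begin{gather}
\big|f(t,X,\xi)-\bar F(s,\zeta,x,p+A^0,h)\big|\le C\eps,\label{e1}\\
\big|\eps E_\perp-\Im(ae^{i\theta})\big|+\big|E_z-\partial_s\bar\psi+\Re\big((\nabla\cdot a)e^{i\theta}\big)\big|\le C\eps,\label{e2}\\
\big|E_\perp+e_z\times B+\nabla\bar\psi\big|+\big|B_z-\operatorname{curl}A^0\big|\le C\eps .\label{e3}
\end{gather}
\end{theorem}

Thus the laser field, the accelerating field $\partial_s\bar\psi$ and the focusing field
$-\nabla\bar\psi$ are all given by the model. The next result shows that the hypothesis is
stable, and that it is met at arbitrarily high intensity.

\begin{theorem}[Regular solutions of the model]\label{T2}
Let $\mathcal G$ be the set of antennas $q$ for which \eqref{Q1}--\eqref{Q4} has a regular
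solution on $[0,L]\times[0,T]$.
\begin{enumerate}
\item[(i)] $\mathcal G$ contains $0$, and it is open for the norm of
$H^{42}([0,L]\times[0,T]\times\T^2)$.
\item[(ii)] Suppose that $\mu$ is even in $p$ and that $L\le\pi/\omega_0$, where
$\omega_0^2=\int(1+|p|^2)h^{-3}\mu\,dp\,dh$. Let $a_1(s)\in\mathbb C^2$ be smooth and vanish for
$s\le0$, and let $0<\zeta_0<T$. Then some $q\in\mathcal G$ vanishes for $\zeta\ge\zeta_0$ and
produces an envelope with $|a|=|a_1(s)|$ for $\zeta\ge\zeta_0$.
\end{enumerate}
\end{theorem}

In (ii), $a_1$ and $T$ are arbitrary, and $\pi/\omega_0$ is half a plasma period. These
examples are planar, and (i) surrounds each of them with three-dimensional ones.

Section \ref{S2} rewrites RVM in variables in which the large field no longer appears, and
explains the strategy. Section \ref{S3} contains the two linear estimates on which the proof
rests. Section \ref{S4} proves Theorem \ref{T1}, and the appendix proves Theorem \ref{T2}.

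\section{Modeling of a Laser-Driven Plasma}\label{S2}

\subsection{Straightening of the Laser Field}

We use $s$ as the time variable, as in Dirac's front form of dynamics \cite{Dir}. We have
$\partial_t=\partial_s+\frac12\partial_r$ and $\partial_z=-\partial_s+\frac12\partial_r$, so that
$\Box=2\partial_s\partial_r-\Delta$. Given $U=(A,\Phi,\psi)$, define the potentials and fields
\begin{equation}\label{pot}
\mathbf A_0=\Phi+\tfrac12\psi,\quad\mathbf A=(A,\Phi-\tfrac12\psi),\quad
E=-\nabla_X\mathbf A_0-\partial_t\mathbf A,\quad B=\nabla_X\times\mathbf A .
\end{equation}
Write $y=(x,r)$, $P=p+A$, $\Pi=(P,h)$ and $\mm=1+|P-A|^2$. Let $b[U]=(V,W)$ be the vector
field on the phase space $(y,\Pi)$ with components
\begin{equation}\label{b}
\begin{gathered}
V^x=\frac{P-A}h,\qquad V^r=\frac{\mm}{2h^2},\qquad
W^P=-\nabla\Phi-\frac{\nabla\mm}{2h}-V^r\nabla\psi,\\
W^h=\Phi+2\partial_r\Phi+\nabla\cdot A-V^x\cdot(\nabla\psi+\partial_rA).
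\end{gathered}
\end{equation}
No derivative in $s$ occurs in $b[U]$. Hence $b[U]$ stays bounded when $A$ has size one and
oscillates in $s/\eps$. Define the moments
\[
N=\int F\,d\Pi,\qquad\chi=\int\frac Fh\,d\Pi,\qquad j=\int\frac PhF\,d\Pi,\qquad\kappa=\int V^rF\,d\Pi,
\]
and put $\varrho=-\nabla\cdot\cP$. The straightened system is
\begin{align}
&\partial_sF+b[U]\cdot\nabla_{y,\Pi}F=0,\label{R0}\\
&(\Box+\partial_s)\Phi=\kappa-\tfrac12n_0+\tfrac12\varrho,\label{R1}\\
&\Box\psi=N-n_0-\partial_r\Phi+\varrho,\label{R2}\\
&(\Box+\chi)A=j+\nabla\Phi+\partial_t\cP.\label{R3}
\end{align}

\begin{lemma}\label{Lred}
Let $(F,U)$ be a smooth solution of \eqref{R0}--\eqref{R3} on $\Omega_\eps$, equal to $(\mu,0)$ if
$s\le0$ or $r\le0$, with $F$ compactly supported in $\Pi\in\{h>0\}$. Then
\begin{equation}\label{gauge}
\partial_s\psi+\partial_r\Phi+\nabla\cdot A+\Phi=0 .
\end{equation}
Moreover, $f=F(s,y,p+A,h)$ and the fields \eqref{pot} solve \eqref{V}--\eqref{past}.
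\end{lemma}

\begin{proof}
The field $b[U]$ is divergence free. Indeed, the contributions of $V^x,V^r,W^P,W^h$ to
$h\operatorname{div}b$ are
\[
-\nabla\cdot A,\qquad-V^x\cdot\partial_rA,\qquad\nabla\cdot A-V^x\cdot\nabla\psi,\qquad
V^x\cdot(\nabla\psi+\partial_rA).
\]
Therefore $\partial_sN+\partial_r\kappa+\nabla\cdot(j-\chi A)=0$. Also
$\partial_t\varrho+\nabla\cdot\partial_t\cP=0$. Set
\[
\mathcal L=\partial_t\mathbf A_0+\nabla_X\cdot\mathbf A=\partial_s\psi+\partial_r\Phi+\nabla\cdot A .
\]
Equations \eqref{R1}--\eqref{R3} now give $\Box(\mathcal L+\Phi)=0$, and \eqref{gauge} follows.

Maxwell's equations with total charge $\rho$ and total current $J$ are equivalent to
\[
\Box\Phi-\partial_s\mathcal L=\tfrac12(\rho+J_z),\qquad\Box\psi-\partial_r\mathcal L=\rho-J_z,\qquad
\Box A+\nabla\mathcal L=J_\perp .
\]
We have $d\xi=(\gamma/h)\,d\Pi$ and $\gamma+\xi_z=\mm/h$. So the electrons contribute $\kappa$, $N$ and
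$j-\chi A$ to the three right-hand sides. With $\mathcal L=-\Phi$ we recover \eqref{R1}--\eqref{R3}.

Finally, along a characteristic of \eqref{V} we have $ds/dt=1-v_z=h/\gamma>0$ and
\begin{align*}
\frac{dP}{dt}&=-(1-v_z)\nabla\Phi-\tfrac12(1+v_z)\nabla\psi+\sum_{i=1}^2v_i\nabla A_i,\\
\frac{dh}{dt}&=-(1-v_z)E_z-v_\perp\cdot(\nabla\psi+\partial_rA).
\end{align*}
By \eqref{gauge},
\begin{equation}\label{Ez}
E_z=\partial_s\psi-\partial_r\Phi=-\Phi-2\partial_r\Phi-\nabla\cdot A .
\end{equation}
Dividing by $1-v_z$, we find that the characteristics are the integral curves of $b[U]$.
\end{proof}

\subsection{Assumptions and Framework}

\noindent\textsc{Profiles.} As is usual in geometric optics \cite{JMR95}, we treat
$\theta\in\R/2\pi\mathbb Z$ as an independent variable. From now on the unknowns are functions of
$(s,\theta,\zeta,x)$ with $s\le L$ and $\zeta\le T$. In \eqref{R0}--\eqref{gauge} we replace $\partial_s$ by
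$D$, where
\[
D=\partial_s+\eps^{-1}\partial_\theta,\qquad\partial_r=\eps\partial_\zeta,\qquad
\Box=2\partial_rD-\Delta,\qquad\nabla_y=(\nabla,\partial_r).
\]
We call the result the \emph{profile system}. On each set $\theta=\theta_0+s/\eps$ it is the
straightened system, with the phase of the antenna shifted by $\theta_0$. The mean over
$\theta$ is written $\langle\cdot\rangle$.

A function is \emph{causal} if it is smooth and vanishes when $s\le0$ or $\zeta\le0$. The linear
wave equations below are ordinary wave equations for each $\theta_0$. A causal source thus
gives a unique causal solution.

\medskip\noindent\textsc{Norms.} The symbol $\partial^\alpha$ and the spaces $C^k$, $H^k$ refer to
$\partial_s,\partial_\theta,\partial_\zeta,\partial_x$, and also to $\partial_\Pi$ when relevant. All of these
commute with $D$. By $O(\eps)$ we mean a bound $C_k\eps$ in every $C^k$. For $\Lambda\ge1$ and
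causal $u$, set
\[
\|u\|=\|e^{-\Lambda(s+\zeta)}u\|_{L^2},\qquad\|u\|_k=\sum_{|\alpha|\le k}\|\partial^\alpha u\| .
\]
The $H^k$ norm is the same sum with $\Lambda=0$. Then
\begin{equation}\label{sob}
\|u\|_k\le\|u\|_{H^k}\le e^{\Lambda(L+T)}\|u\|_k,\qquad\|u\|_{C^{k-3}}\le C\|u\|_{H^k},
\end{equation}
the last bound being for functions independent of $\Pi$. \emph{Constants called $C$ never
depend on $\eps$ or $\Lambda$}, unless the dependence is stated.

Delays in $s$ do not increase $\|\cdot\|$. The weight is a positive superposition of indicator
functions of the rectangles $\{s\le s_1,\ \zeta\le\zeta_1\}$. Hence an inequality between squared
$L^2$ norms that holds on all these rectangles also holds for $\|\cdot\|$, with the same constant.

\medskip\noindent\textsc{Momentum cutoff.} Fix a compact box $\mathcal O\subset\{h>0\}$ whose interior
contains the momentum support of $\bar F$. Fix $\vartheta\in C_c^\infty(\operatorname{int}\mathcal O)$ equal
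to $1$ near that support. We replace $W$ by $\vartheta(\Pi)W$, so that characteristics stay in
$\mathcal O$. Lemma \ref{Lchar} will show that this cutoff is inactive. We write $F[U]$ for the
solution of \eqref{R0} such that $F-\mu$ is causal. Differentiating a transport equation
with field $b$ and integrating along characteristics gives
\begin{equation}\label{Ck}
(D+b\cdot\nabla_{y,\Pi})G=R,\quad G\text{ causal}\quad\Longrightarrow\quad
\|G\|_{C^k}\le C(\|b\|_{C^k})\|R\|_{C^k}.
\end{equation}

\subsection{Comments on Theorem \ref{T1} and Strategy of the Proof}

Straightening removes the factor $\eps^{-1}$ from the force. Since $h>0$, the phase $\theta$ is
non-stationary along every trajectory. An integration by parts in time, as in \cite{CIP},
then produces the ponderomotive force. The main difficulty is stability over
$r\le T/\eps$. An energy estimate in $t$ allows growth like $e^{C/\eps}$, which no finite WKB
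expansion can offset. Two further ingredients are needed.

The first is to average the wave equation over exactly one laser period. The part of a
solution removed by this average behaves like a Schr\"odinger wave, and it is controlled by
the weight in $\zeta$. The part that remains is controlled by the weight in $s$, after an
integration by parts which puts $D$ on the source. For a source averaged over one period,
this derivative is a difference quotient in the slow variable, and it costs no power of $\eps$.

The second concerns derivatives. The force contains $\nabla A$, while the estimate just
described gains no derivative on $A$. It is observed in \cite{CIP} that time averaging in the
nonlinear system loses derivatives, and the dilute assumption is used there to get around
this. Here the plasma only acts on the fields through moments of $F$, and these are as
regular as the potentials. The local mechanism is the smoothing lemma of Han-Kwan and
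Rousset \cite{HR}. We combine it with a half-derivative gain, in the spirit of \cite{GLPS},
to allow for trajectories that refocus in the wake.

The theorem has limits. It uses the smoothness of $\mu$, so it does not cover a cold plasma.
It says nothing behind the window or after the model has broken down. It does not reach
the times $\eps^{-2}$ on which the pulse loses its energy to the wake. On the other hand,
$\mu$ may be linearly unstable, because each electron crosses the window in a bounded time.

\section{Fundamental Estimates}\label{S3}

\subsection{Obstruction to Uniform Estimates}

After conjugation by the weight, $\Box+1$ has symbol
$2(\Lambda+i\sigma)(\eps\Lambda+i\tau)+|\mathsf k|^2+1$, where $\sigma,\tau,\mathsf k$ are the frequencies of
$D,\partial_r,\nabla$. At $\sigma=\eps^{-1/2}$, $\tau=\frac12\eps^{1/2}$ and $\mathsf k=0$, it equals
$2\eps\Lambda^2+3i\Lambda\eps^{1/2}$. So the solution operator is not uniformly bounded on $L^2$.
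The bad frequencies lie between the plasma frequency $1$ and the laser frequency
$\eps^{-1}$. We introduce a norm for sources which penalizes them, and which is compatible with
multiplication by $e^{i\theta}$.

\subsection{Time Averaging in the Wave Equation}

Let $\ell=2\pi\eps$, and define
\[
\cM u(s,\theta)=\frac1\ell\int_0^\ell u\Big(s-\tau,\theta-\frac\tau\eps\Big)d\tau,\qquad
\delta u(s,\theta)=\frac{u(s,\theta)-u(s-\ell,\theta)}\ell .
\]
By periodicity in $\theta$ and the fundamental theorem of calculus,
\begin{equation}\label{avg}
D\cM=\cM D=\delta,\qquad\|\cM u\|\le\|u\|,\qquad\|\delta u\|\le\|\partial_su\|,\qquad
\|u-\cM u\|\le\pi\eps\|Du\| .
\end{equation}
For a causal $S$, let
\[
[S]=\|S\|+\inf\big\{\|Q\|+\|Q_0\|:\ \delta S=\nabla_y\cdot Q+Q_0,\ \ Q,Q_0\text{ causal}\big\}.
\]
This norm has three properties:
\begin{gather}
[S]\le\|S\|+\|\partial_sS\|,\label{p1}\\
[S]\le\|S\|+\|Q\|+\|Q_0\|\quad\text{if }DS=\nabla_y\cdot Q+Q_0,\label{p2}\\
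[cS]\le C\|c\|_{C^1}[S].\label{p3}
\end{gather}
The first two follow from \eqref{avg}. The third follows from
$\delta(cS)=c\,\delta S+(\delta c)S(\cdot-\ell)$ and $c\nabla_y\cdot Q=\nabla_y\cdot(cQ)-\nabla_yc\cdot Q$.

\begin{lemma}[Uniform estimate for the wave operator]\label{Lwave}
Let $\chi$ be smooth, with $0\le\chi\le K$, $|D\chi|\le K$ and $\int_{\T^2}\chi\,dx\ge1/K$. There is
$C=C(K,L)$ such that, for $\Lambda\ge C$, every causal solution of $(\Box+\chi)u=S$ satisfies
\[
\|u\|\le C\Lambda^{-1/2}[S].
\]
The same holds for $\chi=0$ if $u$ has mean zero in $x$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The oscillating part.} Multiply $\Box u=S-\chi u$ by $e^{-2\Lambda(s+\zeta)}Du$ and
integrate. The boundary terms at $s=L$ and $\zeta=T$ are nonnegative. So
$2\eps\Lambda\|Du\|^2\le\|S-\chi u\|\,\|Du\|$, and \eqref{avg} gives
\begin{equation}\label{hi}
\|u-\cM u\|\le C\Lambda^{-1}(\|S\|+\|u\|).
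\end{equation}

\textbf{Step 2: An auxiliary estimate.} Let $\varphi,G,g$ be causal, with $(\Box+\chi)\varphi=G$ and
$DG=g$. We claim that
\begin{equation}\label{aux}
\|\varphi\|+\|\nabla_y\varphi\|\le C\Lambda^{-1/2}\|g\| .
\end{equation}
Up to divergences in $x$, the multipliers $D\varphi$ and $\partial_r\varphi$ give
\begin{align*}
\tfrac12D(|\nabla\varphi|^2+\chi\varphi^2)+\partial_r|D\varphi|^2&=\tfrac12(D\chi)\varphi^2+D(G\varphi)-g\varphi,\\
D|\partial_r\varphi|^2+\tfrac12\partial_r|\nabla\varphi|^2&=(G-\chi\varphi)\partial_r\varphi .
\end{align*}
Fix $\zeta_1\le T$. Let $e(s)$ and $m(s)$ be the integrals of $\varphi^2+|\nabla_y\varphi|^2$ and of $g^2$
over $\theta$, $x$ and $\zeta\le\zeta_1$. The corresponding integral of $G^2$ is at most $L\int_0^sm$.
By Poincar\'e's inequality and the hypotheses on $\chi$,
\[
\int_{\T^2}\varphi^2\le C\int_{\T^2}(|\nabla\varphi|^2+\chi\varphi^2).
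\]
Integrate the two identities and drop the nonnegative fluxes at $\zeta_1$. This gives
$e(s)\le C\int_0^s(e+m)$, hence $e(s)\le C\int_0^sm$ by Gr\"onwall's lemma. Multiply by
$e^{-2\Lambda s}$, integrate in $s$, and superpose in $\zeta_1$ to obtain \eqref{aux}.

\textbf{Step 3: The averaged part.} We have $(\Box+\chi)\cM u=\Sigma$, where
$\Sigma=\cM S+\chi\cM u-\cM(\chi u)$. By \eqref{avg},
\[
D\Sigma=\delta S+(D\chi)\cM u-(\delta\chi)\,u(\cdot-\ell),\qquad|\delta\chi|\le K .
\]
We argue by duality. Let $g$ be a test function supported in $0<s<L$, $0<\zeta<T$. Solve
$DG=g$ and $(\Box+\chi)\varphi=G$ backwards, so that $G$ and $\varphi$ vanish near $s=L$ and near
$\zeta=T$. Then $(\Box+\chi)D\varphi=g-(D\chi)\varphi$. Integration by parts produces no boundary term,
and
\[
\int(\cM u)\,g=\int\Sigma\,D\varphi+\int(D\chi)(\cM u)\varphi=-\int(D\Sigma)\varphi+\int(D\chi)(\cM u)\varphi .
\]
Let $\|\cdot\|_*$ be the $L^2$ norm on $[0,L]\times[0,T]$ with weight $e^{\Lambda(s+\zeta)}$. Writing
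$\delta S=\nabla_y\cdot Q+Q_0$, we get
\[
\Big|\int(\cM u)\,g\Big|\le C\big([S]+\|u\|\big)\big(\|\varphi\|_*+\|\nabla_y\varphi\|_*\big).
\]
After the reflection $(s,\theta,\zeta)\mapsto(L-s,-\theta,T-\zeta)$, estimate \eqref{aux} bounds the last
factor by $C\Lambda^{-1/2}\|g\|_*$. Hence $\|\cM u\|\le C\Lambda^{-1/2}([S]+\|u\|)$. Add \eqref{hi} and absorb
$\|u\|$. If $\chi=0$, use test functions of mean zero in $x$.
\end{proof}

The gauge \eqref{gauge} was chosen so that the equation for $\Phi$ needs no averaging.

\begin{lemma}\label{Ldamp}
If $u$ is causal and $(\Box+D)u=S$, then $\|u\|\le\Lambda^{-1}\|S\|$ and $[\nabla_yu]\le C\|S\|$.
\end{lemma}

\begin{proof}
The multiplier $Du$ gives $\|Du\|^2+\Lambda\|\nabla u\|^2\le\|S\|\,\|Du\|$. The multiplier $\partial_ru$
gives $2\Lambda\|\partial_ru\|\le\|S-Du\|$. Also $\Lambda\|u\|\le\|Du\|$. Conclude with \eqref{p2} and
$D\nabla_yu=\nabla_yDu$.
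\end{proof}

\subsection{Velocity Averages along the Oscillating Flow}

The next lemma requires no regularity of the coefficients in $s$ or $\theta$. This is why it is
uniform in $\eps$.

\begin{lemma}[Recovery of one derivative]\label{Lvel}
Let $V$ be given by \eqref{b}. Let $u(s,\theta,\zeta,x)$ and $R$ be causal, and let $g$ be the
causal vector-valued solution of
\begin{equation}\label{geq}
(D+V\cdot\nabla_y+W\cdot\nabla_\Pi)g=\mathsf Bg+\sum_i\Gamma_i\,\partial_{y_i}u+R .
\end{equation}
Assume that $W,\mathsf B,\Gamma_i,R$ vanish for $\Pi\notin\operatorname{supp}\vartheta$. Assume that
$A,W,\mathsf B,\Gamma_i$ and their derivatives in $(y,\Pi)$ up to order $10$ are bounded by $K$. Then,
for every $\phi\in C^\infty(\{h>0\})$,
\[
\Big[\int\phi(\Pi)\,g\,d\Pi\Big]\le C(K,\phi)\big(\|u\|+\|R\|\big).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Reductions.} It suffices to prove
\begin{equation}\label{mom}
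\Big\|\int\phi\,g\,d\Pi\Big\|\le C(\|u\|+\|R\|)
\end{equation}
for weights $\phi$ that may depend on all variables and have bounded derivatives in $(y,\Pi)$ up
to order $9$. Indeed, for $\phi=\phi(\Pi)$ and $\gamma_i=\int\phi\Gamma_i\,d\Pi$,
\begin{align*}
D\!\int\phi g={}&-\nabla_y\cdot\int\phi Vg+\int\big(\phi\nabla_y\cdot V+\nabla_\Pi\cdot(\phi W)+\phi\mathsf B\big)g\\
&+\sum_i\big(\partial_{y_i}(\gamma_iu)-(\partial_{y_i}\gamma_i)u\big)+\int\phi R,
\end{align*}
and \eqref{p2} applies.

It is enough to prove \eqref{mom} without weight, on each rectangle
$\{s\le s_1,\ \zeta\le\zeta_1\}$ and for each fixed $\theta_0=\theta-s/\eps$. Then $D$ becomes $\partial_s$. We
use the variable $r$, so that $y\in Y=\T^2\times\R$. Since $V^r>0$, the solution for $r<r_1$ only
depends on the data for $r<r_1$. We may therefore extend the coefficients to all $r$ with
comparable bounds, cut $u$ and $R$ off just below $r_1=\zeta_1/\eps$, and prove the estimate on the
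whole of $Y$. We also cut $\phi$ off inside $\mathcal O$, and modify $V$ outside $\mathcal O$ to make it
bounded with its derivatives. The contribution of $R$ is handled by the $L^2$ estimate for
transport equations, so we take $R=0$.

Let $Z=(y,\Pi)$. Let $Y_{s',s}(Z)$ be the position at time $s'$ of the characteristic passing
through $Z$ at time $s$. The flow and the propagator of $\mathsf B$ have bounded derivatives in $Z$ up
to order $10$. In the rest of the proof, an \emph{amplitude} is a function supported in a fixed
compact subset of $\operatorname{int}\mathcal O$ in $\Pi$, with bounded derivatives in $Z$. No step needs
more than the derivatives available.

\textbf{Step 2: Nearby times.} For an interval $I$ and an amplitude $G$, put
\[
\mathcal Kw(s,y)=\int_I\int G(s,s',y,\Pi)\,w\big(s',Y_{s',s}(y,\Pi)\big)\,d\Pi\,ds',\qquad s\in I .
\]
We claim that there is $\tau_0=\tau_0(K)>0$ such that, if $|I|\le\tau_0$,
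\begin{equation}\label{K}
\mathcal K:L^2(I;H^{-1}(Y))\to L^2(I\times Y)\quad\text{is bounded.}
\end{equation}
Define $\mathsf v$ by $Y_{s',s}(y,\Pi)=y-(s-s')\mathsf v$. It is the time average of $V$ along the
characteristic. Let $A_*$ and $\varsigma\ge0$ be the mean and the variance of $A(\cdot,y)$ between $s'$
and $s$. In $C^1(\mathcal O)$,
\[
\mathsf v=\Big(\frac{P-A_*}h,\ \frac{1+\varsigma+|P-A_*|^2}{2h^2}\Big)+\text{an error of size }C|s-s'| .
\]
The leading map is a diffeomorphism from $\{h>0\}$ onto the convex set
$\{2\mathsf v^r>|\mathsf v^x|^2\}$, with inverse
\[
h=\Big(\frac{1+\varsigma}{2\mathsf v^r-|\mathsf v^x|^2}\Big)^{1/2},\qquad P=A_*+h\mathsf v^x .
\]
It is thus bi-Lipschitz on $\mathcal O$, uniformly for bounded $(A_*,\varsigma)$. So is $\Pi\mapsto\mathsf v$
when $\tau_0$ is small. Changing variables,
\[
\mathcal Kw(s,y)=\int_I\int\tilde G(s,s',y,\mathsf v)\,w\big(s',y-(s-s')\mathsf v\big)\,d\mathsf v\,ds',
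\]
where $\tilde G$ has bounded support in $\mathsf v$ and is bounded in $C^4_{y,\mathsf v}$.

Let $\mathcal K^{y'}$ be this operator with the argument $y$ of $\tilde G$ frozen at $y'$. For $|\beta|\le2$,
the operator $\partial_{y'}^\beta\mathcal K^{y'}$ acts on the Fourier mode $\mathsf k$ by a kernel in $(s,s')$
bounded by $C(1+|s-s'||\mathsf k|)^{-2}$. Even after multiplication by $1+|\mathsf k|$, this kernel has a
bounded integral in $s$ and in $s'$. By Schur's test and Plancherel's theorem,
$\partial_{y'}^\beta\mathcal K^{y'}$ satisfies \eqref{K} uniformly in $y'$.

For $y\in Y_n=\T^2\times[n,n+1]$, Sobolev's embedding in $y'$ gives
\[
|\mathcal Kw(s,y)|^2\le C\sum_{|\beta|\le2}\int_{Y_n}|\partial_{y'}^\beta\mathcal K^{y'}w(s,y)|^2\,dy'.
\]
The right-hand side only involves $w$ within a bounded distance of $Y_n$. Write
$w=w_0+\sum\partial_{y_i}w_i$ with $w_i\in L^2$, localize the $w_i$ near $Y_n$, integrate, and sum over $n$.
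This proves \eqref{K}.

\textbf{Step 3: Half a derivative.} For $|I|\le\tau_0$, $s_I\in I$ and an amplitude $\Gamma$, put
\[
\cX[\Gamma]w(Z)=\int_I\Gamma(s,Z)\,w\big(s,Y_{s,s_I}(Z)\big)\,ds .
\]
We claim that
\begin{equation}\label{X}
\|\cX w\|_{H^{1/2}_Z}+\|\cX\partial_{y_i}w\|_{H^{-1/2}_Z}\le C\|w\|_{L^2(I\times Y)} .
\end{equation}
A change of variables by the flow shows that $\cX^*\cX$ is an operator of type $\mathcal K$. It is
symmetric, so by \eqref{K}, duality and interpolation it maps $L^2H^{-1/2}$ to $L^2H^{1/2}$. Hence
\begin{equation}\label{X0}
\cX:L^2(I;H^{-1/2}(Y))\to L^2_Z\quad\text{is bounded.}
\end{equation}
Differentiating in $Z$ and applying \eqref{X0}, we see that $\cX$ maps $L^2H^{1/2}$ to $H^1_Z$.
Interpolation gives the first bound in \eqref{X}.

Next, $(\partial_{y_i}w)(s,Y_{s,s_I})=\sum_lc_l\,\partial_{Z_l}\big(w(s,Y_{s,s_I})\big)$, where the $c_l$ are
entries of the inverse Jacobian matrix of the flow. So
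\[
\cX[\Gamma]\partial_{y_i}w=\sum_l\Big(\partial_{Z_l}\cX[\Gamma c_l]w-\cX[\partial_{Z_l}(\Gamma c_l)]w\Big).
\]
By \eqref{X0}, the operator $\cX\partial_{y_i}$ maps $L^2H^{-1/2}$ to $H^{-1}_Z$. It also maps $L^2H^{1/2}$ to
$L^2_Z$. Interpolation gives the second bound.

\textbf{Step 4: Conclusion.} Split $[0,s_1]$ into a bounded number of intervals of length at
most $\tau_0$. Restrict the source in \eqref{geq} to one interval $I$, and observe the moment on
an interval $J$. If $J$ precedes $I$ the moment vanishes. If $J=I$, Duhamel's formula expresses it
as a sum of terms $\mathcal K\partial_{y_i}u$, and \eqref{K} applies.

Suppose that $J$ comes after $I$. At the right endpoint of $I$, the components of $g$ are sums of
terms $\cX\partial_{y_i}u$. By \eqref{X} they are bounded in $H^{-1/2}_Z$. The homogeneous equation
carries this bound to the left endpoint of $J$, since its solution operator is bounded on
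$H^{\pm1}_Z$. The map from this value of $g$ to the moment on $J$ is, entry by entry, the adjoint of an
operator $\cX$. By \eqref{X} it is bounded from $H^{-1/2}_Z$ to $L^2(J\times Y)$. This proves \eqref{mom}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}

Let the given regular solution correspond to the antenna $q_0$. With Theorem \ref{T2} in view,
we solve the profile system for an antenna $q$ that may differ from $q_0$, and we set
\[
\eta_k=\eps+\|q-q_0\|_{H^{k+2}} .
\]
For Theorem \ref{T1}, $q=q_0$ and $\eta_k=\eps$.

The field $b[U]$ involves $\psi$ only through $\nabla\psi$. Let $\mathbb P$ subtract the mean in $x$. Until
Subsection \ref{Sfin} we require $\psi=\mathbb P\psi$ and we apply $\mathbb P$ to \eqref{R2}.

\subsection{Asymptotics of the Characteristic Curves}

Put $A^0=\bar A+\Re(ae^{i\theta})$ and $\kappa^0=\int(1+|P-A^0|^2)(2h^2)^{-1}\bar F\,d\Pi$. Let $\Phi^1$ be the
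primitive in $\theta$, with mean zero, of $\kappa^0-\langle\kappa^0\rangle$. Our approximate solution is
\[
U^a=(A^0,\ \bar\Phi+\eps\Phi^1,\ \mathbb P\bar\psi),\qquad F^a=F[U^a].
\]
The moments of $F^a$ also carry the superscript $a$.

\begin{lemma}[Averaging of the flow]\label{Lchar}
\begin{enumerate}
\item[(i)] There are $\eta_\circ,c>0$ with the following property. If $u$ is causal and
\begin{equation}\label{small}
\eps+\|u\|_{C^1}\le\eta_\circ,
\end{equation}
then $\vartheta=1$ near the support of $F[U^a+u]$, and the moment $\chi$ of this density satisfies
$\chi\ge0$ and $\int_{\T^2}\chi\,dx\ge c$.
\item[(ii)] $F^a=\bar F+O(\eps)$.
\item[(iii)] For small $\eps$, the pair $(F^a,U^a)$ solves \eqref{R1}--\eqref{R3} up to a causal error
$\mathcal E$ with $\|\mathcal E\|_{H^{k+1}}\le C_k\eta_k$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $Z=(x,\Pi)$. Let $b_0$ be the $Z$ part of $b[U^a]$, with the terms $\eps\Phi^1$,
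$\partial_r\Phi$ and $\partial_rA$ removed. We have $\langle1+|P-A^0|^2\rangle=\bar\mm$. By \eqref{Q4}, the mean
$\bar b=\langle b_0\rangle$ is therefore the vector field \eqref{Q1}, with the cutoff $\vartheta$. Let $b_1$ be
the primitive in $\theta$, with mean zero, of $b_0-\bar b$.

Along a characteristic of $b[U^a+u]$ we have $d\theta/ds=1/\eps$, and $\zeta$ varies by at most $C\eps$.
Hence
\[
\Big|\frac d{ds}(Z-\eps b_1)-\bar b(s,\zeta,Z)\Big|\le C(\eps+\|u\|_{C^1}).
\]
This is the integration by parts in the fast phase. By Gr\"onwall's lemma, the characteristic
stays within $C(\eps+\|u\|_{C^1})$ of the one of \eqref{Q1} with the same end point. This gives the
claim on the support, and also $|F[U^a+u]-\bar F|\le C(\eps+\|u\|_{C^1})$. The first equation in
\eqref{Q3} gives $\iint\bar F\,d\Pi\,dx=n_0|\T^2|$. Since $h$ is bounded on $\mathcal O$, (i) follows.

The function $\bar F-\eps b_1\cdot\nabla_Z\bar F$ solves the transport equation of $F^a$ up to $O(\eps)$. So
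(ii) follows from \eqref{Ck}.

For (iii), note that $\Box=2\partial_\theta\partial_\zeta-\Delta+2\eps\partial_s\partial_\zeta$. Up to $O(\eps)$,
\[
(\Box+D)(\bar\Phi+\eps\Phi^1)=(\partial_s-\Delta)\bar\Phi+\partial_\theta\Phi^1,\qquad\Box\bar\psi=-\Delta\bar\psi,
\]
\[
\Box A^0=-\Delta\bar A+\Re\big((2i\partial_\zeta a-\Delta a)e^{i\theta}\big).
\]
Moreover, $\varrho$ and $\partial_t\cP-\Re(qe^{i\theta})$ are $\eps$ times first derivatives of $q$. Now use (ii),
\eqref{Q2} and \eqref{Q3}.
\end{proof}

\subsection{Uniform Bounds for the Iteration}

Given $U=U^a+u$ satisfying \eqref{small}, compute $N,\chi,j,\kappa$ from $F[U]$ and $U$. Define
$U^+=U^a+u^+$ by solving, in this order,
\begin{equation}\label{iter}
\begin{gathered}
(\Box+D)\Phi^+=\kappa-\tfrac12n_0+\tfrac12\varrho,\qquad\Box\psi^+=\mathbb P(N-\partial_r\Phi^++\varrho),\\
(\Box+\chi)A^+=j+\nabla\Phi^++\partial_t\cP .
\end{gathered}
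\end{equation}
If $u$ is causal, so is $u^+$. A fixed point solves the profile system.

\begin{lemma}[Response of the plasma]\label{Lresp}
Let $U_i=U^a+u_i$, $i=1,2$, satisfy \eqref{small}. Put $u=u_1-u_2$ and $G=F[U_1]-F[U_2]$. Assume
one of the following:
\begin{enumerate}
\item[(a)] $k=0$ and $\|u_1\|_{H^{39}},\|u_2\|_{H^{39}}\le K$;
\item[(b)] $k\ge40$, $u_2=0$ and $\|u_1\|_{H^{k-1}}\le K$.
\end{enumerate}
Then, for $|\alpha|\le k$ and $\phi\in C^\infty(\{h>0\})$,
\[
\Big[\partial^\alpha\!\int\phi\,G\,d\Pi\Big]+\|\kappa_1-\kappa_2\|_k\le C(k,K,\phi)\|u\|_k .
\]
\end{lemma}

\begin{proof}
Write $b_i=b[U_i]$ and $F_i=F[U_i]$. Then
\begin{equation}\label{G}
(D+b_1\cdot\nabla_{y,\Pi})G=-(b_1-b_2)\cdot\nabla_{y,\Pi}F_2 .
\end{equation}
The field \eqref{b} is affine in $\nabla_yU$. Thus
\begin{equation}\label{db}
b_1-b_2=\mathsf c(A_1,\Pi)\nabla_yu+\mathsf d(U_1,U_2,\nabla_yU_2,\Pi)\,u
\end{equation}
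with smooth $\mathsf c$ and $\mathsf d$. In case (a), \eqref{sob} and \eqref{Ck} bound $b_i$ and $F_i$ in $C^{35}$, and
Lemma \ref{Lvel} applies directly to \eqref{G}.

In case (b), $b_1$, $F_1$ and $G$ are bounded in $C^{k-5}$, while $b_2$ and $F_2$ are bounded in every
$C^n$. Let $g$ be the vector of all $\partial^\alpha G$ with $|\alpha|\le k$, including derivatives in $\Pi$.
Differentiating \eqref{G} produces the commutators
\[
\partial^\beta b_1\cdot\nabla_{y,\Pi}\partial^{\alpha-\beta}G,\qquad0\ne\beta\le\alpha .
\]
If $|\beta|\le k/2$, then $\partial^\beta b_1$ is bounded in $C^{10}$, and the term has the form $\mathsf Bg$. If
$|\beta|>k/2$, write $\partial^\beta b_1=\partial^\beta b_2+\partial^\beta(b_1-b_2)$. The first part again has the form
$\mathsf Bg$. In the second part, the factor $\nabla_{y,\Pi}\partial^{\alpha-\beta}G$ is bounded in $C^{10}$. Therefore
\[
(D+b_1\cdot\nabla_{y,\Pi})g=\mathsf Bg+\sum_{|\beta|\le k}\Gamma_\beta\,\partial^\beta(b_1-b_2),
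\]
with $\mathsf B$ and $\Gamma_\beta$ bounded in $C^{10}$. We may multiply them by $\vartheta$, by Lemma \ref{Lchar}.

By \eqref{db},
\[
\partial^\beta(b_1-b_2)=\mathsf c(A_1,\Pi)\nabla_y\partial^\beta u+R_\beta,\qquad\|R_\beta\|\le C\|u\|_k\ \text{ for }\Pi\in\mathcal O.
\]
Indeed, each term of $R_\beta$ contains $u$ or a derivative of $u$, no derivative of $u$ has order above
$k$, and all factors but at most one are bounded pointwise. Lemma \ref{Lvel} now gives the bound
on the moments.

Finally, $\kappa$ is a polynomial of degree two in $A$, whose coefficients are moments of $F$ with
weights depending only on $\Pi$. Its bound follows from the Leibniz rule in the same way.
\end{proof}

\begin{lemma}\label{Lstep}
Let $k\ge40$. Let $u$ satisfy \eqref{small} and $\|u\|_{H^{k-1}}\le K$. There is $C=C(k,K)$ such that, for
$\Lambda\ge C$,
\begin{equation}\label{step}
\|u^+\|_k\le C\Lambda^{-1/2}\Big(\|u\|_k+\|u^+\|_k+\|u^+\|_{C^{k-10}}\|u\|_k+\eta_k\Big).
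\end{equation}
If $u_1,u_2$ satisfy \eqref{small}, and $u_1,u_2,u_2^+$ are bounded by $K$ in $H^{39}$, then for $\Lambda\ge C(K)$
\begin{equation}\label{contr}
\|u_1^+-u_2^+\|\le C(K)\Lambda^{-1/2}\|u_1-u_2\| .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{Lchar}(iii), the components of $u^+$ solve
\begin{align*}
(\Box+D)u_\Phi^+&=\kappa-\kappa^a+\mathcal E_1,\\
\Box u_\psi^+&=\mathbb P(N-N^a-\partial_ru_\Phi^+)+\mathcal E_2,\\
(\Box+\chi)u_A^+&=j-j^a-(\chi-\chi^a)A^0+\nabla u_\Phi^++\mathcal E_3 .
\end{align*}
By \eqref{p1}, $[\partial^\alpha\mathcal E]\le C\eta_k$ for $|\alpha|\le k$. The coefficient $\chi$ satisfies the hypotheses
of Lemma \ref{Lwave}. This follows from Lemma \ref{Lchar}(i) and the identity
\[
D\chi=-\nabla_y\cdot\int\frac VhF\,d\Pi-\int\frac{W^h}{h^2}F\,d\Pi .
\]

Apply $\partial^\alpha$ with $|\alpha|\le k$, and put $\mathcal N=\|u\|_k+\eta_k$. Lemmas \ref{Ldamp} and \ref{Lresp} give
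\[
\|\partial^\alpha u_\Phi^+\|\le C\Lambda^{-1}\mathcal N,\qquad[\nabla_y\partial^\alpha u_\Phi^+]\le C\mathcal N .
\]
With Lemma \ref{Lresp} and \eqref{p3}, it follows that $\partial^\alpha$ of the other two right-hand sides has
norm $[\cdot]$ at most $C\mathcal N$.

There remain the commutators $\partial^\beta\chi\,\partial^{\alpha-\beta}u_A^+$ with $\beta\ne0$. By \eqref{p1},
$[\partial^{\alpha-\beta}u_A^+]\le2\|u^+\|_k$. If $|\beta|\le k/2$, then \eqref{p3} bounds the commutator by
$C\|u^+\|_k$. If $|\beta|>k/2$, the same bound holds for the part containing $\partial^\beta\chi^a$. For the
other part, \eqref{p3} and Lemma \ref{Lresp} give
\[
\big[\partial^\beta(\chi-\chi^a)\,\partial^{\alpha-\beta}u_A^+\big]\le C\|u^+\|_{C^{k-10}}\|u\|_k .
\]
Lemma \ref{Lwave} then yields \eqref{step}.

For \eqref{contr}, subtract the two copies of \eqref{iter}. The equation for $A$ becomes
\[
(\Box+\chi_1)(A_1^+-A_2^+)=j_1-j_2-(\chi_1-\chi_2)A_2^++\nabla(\Phi_1^+-\Phi_2^+).
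\]
Argue as above with $\alpha=0$, using case (a) of Lemma \ref{Lresp}.
\end{proof}

\begin{proposition}\label{P}
There is $\eta_*>0$ such that, if $\eta_{40}\le\eta_*$, the iteration \eqref{iter} has a fixed point
$U^\eps=U^a+u^\eps$ satisfying \eqref{small}. It is smooth, and
\[
\|u^\eps\|_{H^k}\le C_k\eta_k\qquad\text{for all }k\ge40 .
\]
The constants $C_k$ may depend on $q$, but not on $\eps$.
\end{proposition}

\begin{proof}
Let $u_0=0$ and $u_{n+1}=u_n^+$. Take $k=40$ and $K=1$ in Lemma \ref{Lstep}. Fix $\Lambda$ so large that the
factors $C\Lambda^{-1/2}$ in \eqref{step} and \eqref{contr} are at most $1/5$. Then use \eqref{sob} to choose
$\eta_*$ so small that any $u$ with $\|u\|_{40}\le\eta_{40}\le\eta_*$ satisfies \eqref{small} and $\|u\|_{H^{40}}\le1$,
and also
\[
\|w\|_{C^{30}}\|u\|_{40}\le\|w\|_{40}\quad\text{for every causal }w .
\]
If $\|u_n\|_{40}\le\eta_{40}$, then \eqref{step} gives
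$\|u_{n+1}\|_{40}\le\frac15(2\eta_{40}+2\|u_{n+1}\|_{40})$. Hence $\|u_{n+1}\|_{40}\le\eta_{40}$. So this bound holds
for all $n$, and \eqref{contr} shows that $(u_n)$ converges in $L^2$.

Now let $k>40$, and suppose that $(u_n)$ is bounded in $H^{k-1}$, uniformly in $n$ and $\eps$. Then it
is bounded in $C^{k-10}$. For a larger $\Lambda$, independent of $n$ and $\eps$, estimate \eqref{step} gives
\[
\|u_{n+1}\|_k\le\tfrac12\|u_n\|_k+\eta_k .
\]
Thus $\|u_n\|_k\le2\eta_k$ for all $n$. By induction and interpolation, $(u_n)$ converges in every
$H^k$, and its limit is the required fixed point.
\end{proof}

\subsection{Existence up to the Diffraction Time}\label{Sfin}

Take $q=q_0$ and $\eps\le\eps_0=\eta_*$, and put $F^\eps=F[U^\eps]$. By Proposition \ref{P}, equation \eqref{G},
estimate \eqref{Ck} and Lemma \ref{Lchar}(ii),
\begin{equation}\label{conv}
U^\eps=(A^0,\bar\Phi,\mathbb P\bar\psi)+O(\eps),\qquad F^\eps=\bar F+O(\eps).
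\end{equation}
The cutoff $\vartheta$ is inactive on the support of $F^\eps$. Add to $\psi^\eps$ the causal solution of the mean
in $x$ of \eqref{R2}. This does not change $b[U^\eps]$, and the full profile system now holds.

Restrict to $\theta=s/\eps$ and apply Lemma \ref{Lred}. We obtain a smooth solution of RVM on
$\Omega_\eps$. It equals $(\mu,0,0)$ if $s\le0$ or $r\le0$, and in particular if $t\le0$. Its momentum
support is bounded uniformly in $\eps$, because $\Pi\in\mathcal O$ and $A^\eps$ is bounded.

Estimate \eqref{e1} follows from \eqref{conv}. By \eqref{pot},
\[
\eps E_\perp=-\partial_\theta A-\eps\big(\partial_sA+\tfrac12\partial_rA+\nabla\Phi+\tfrac12\nabla\psi\big),
\]
\[
E_\perp+e_z\times B=-\nabla\psi-\partial_rA,\qquad B_z=\operatorname{curl}A .
\]
Together with \eqref{Ez}, \eqref{Q4} and \eqref{conv}, these identities give \eqref{e2} and \eqref{e3}.

For uniqueness, fix $\eps$ and let $(\tilde f,\tilde E,\tilde B)$ be the difference of two $C^1$ solutions with
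bounded momentum support. The set $\Omega_\eps\cap\{t\ge0\}$ is compact. Let $e(t)$ be the integral of
$\int\tilde f^2d\xi+|\tilde E|^2+|\tilde B|^2$ over its section at time $t$. The fluxes through the null
boundaries $s=L$ and $r=T/\eps$ are outgoing, since $|v|<1$ and
$2|\tilde E\times\tilde B|\le|\tilde E|^2+|\tilde B|^2$. Hence $e(t)\le C_\eps\int_0^te$, and $e=0$. Theorem \ref{T1} is
proved.\qed

\section{Appendix: Regular Solutions of the Model}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
The equilibrium shows that $0\in\mathcal G$. Let $q_0\in\mathcal G$ and $\|q-q_0\|_{H^{42}}\le\eta_*/2$. For
$\eps\le\eta_*/2$, Proposition \ref{P} gives profiles $(F^\eps,U^\eps)$ with $\psi^\eps=\mathbb P\psi^\eps$. They are bounded in
every $C^k$, and their momentum support lies in $\mathcal O$. Along a sequence $\eps\to0$ they converge
in $C^\infty$ to some $(F,A,\Phi,\psi)$.

Multiplying \eqref{R0} and \eqref{R1} by $\eps$ shows that $F$ and $\Phi$ do not depend on $\theta$. Neither
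do $N$, $\chi$ and $j$. The other two equations become
\[
(2\partial_\theta\partial_\zeta-\Delta)\psi=\mathbb PN,\qquad
(2\partial_\theta\partial_\zeta-\Delta+\chi)A=j+\nabla\Phi+\Re(qe^{i\theta}).
\]
Consider the Fourier modes in $\theta$ of $\psi$ with index $n\ne0$, and those of $A$ with $|n|\ge2$. They
solve homogeneous Schr\"odinger equations with real potentials and zero data at $\zeta=0$. So they
vanish. Hence $A=\bar A+\Re(ae^{i\theta})$, and $a$ solves \eqref{Q2}.

Now average \eqref{R0}--\eqref{R3} in $\theta$ and pass to the limit. Do the same with $\mathbb P$ applied to
\eqref{gauge}, which holds for each $\theta_0$ by the argument of Subsection \ref{Sfin}. The limit
transport field is divergence free, so $\int N\,dx$ does not depend on $s$ and $\mathbb PN=N-n_0$.
Choose the mean of $\bar\psi$ in $x$ so that the mean of \eqref{Q4} holds. We obtain a regular solution
of \eqref{Q1}--\eqref{Q4}, and so $q\in\mathcal G$.
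\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Let $\beta(\zeta)$ be smooth and nonnegative, equal to $0$ for $\zeta\le0$ and to $1$ for $\zeta\ge\zeta_0$. We look
for a solution independent of $x$, of the form
\[
\bar A=0,\qquad\bar\psi=-\varphi,\qquad\bar\Phi=\partial_s\varphi,\qquad\bar F=\mu(P,h-\varphi),\qquad
|a|=\beta(\zeta)|a_1(s)| .
\]
Then \eqref{Q1} and \eqref{Q4} hold. So do the first two equations in \eqref{Q3}, because $\mu$ is even in
$P$ and $\int\mu\,dP\,dh=\int(1-v_z)\mu\,d\xi=n_0$. The last one becomes
\begin{equation}\label{ode}
\partial_s^2\varphi=\int\frac{1+|P|^2+\frac12\beta^2|a_1|^2}{2(h+\varphi)^2}\,\mu\,dP\,dh-\frac{n_0}2,
\qquad\varphi=0\ \text{ for }s\le0 .
\end{equation}
We have $\int(1+|P|^2)(2h^2)^{-1}\mu\,dP\,dh=\frac12\int(1+v_z)\mu\,d\xi=n_0/2$. By convexity of
$\varphi\mapsto(h+\varphi)^{-2}$, the function $w=\partial_s^2\varphi+\omega_0^2\varphi$ is therefore nonnegative as long as the
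solution exists. For $s\le\pi/\omega_0$ it follows that
\[
\varphi(s)=\frac1{\omega_0}\int_0^s\sin\big(\omega_0(s-s')\big)w(s')\,ds'\ge0 .
\]
The right-hand side of \eqref{ode} is smooth and bounded for $\varphi\ge0$. So $\varphi$ exists and is smooth
for $s\le L$, it vanishes for $\zeta\le0$, and $\bar F$ has compact support in $\{h>0\}$.

Finally, with $\bar\chi=\int\bar F/h\,dP\,dh$, set
\[
a=\beta\,a_1\exp\Big(\frac i2\int_0^\zeta\bar\chi\,d\zeta'\Big),\qquad
q=2i\beta'\,a_1\exp\Big(\frac i2\int_0^\zeta\bar\chi\,d\zeta'\Big),
\]
and extend $q$ smoothly to $s>L$. Then \eqref{Q2} holds, and $q=0$ for $\zeta\ge\zeta_0$.
\end{proof}

\end{document}
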